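# An almost-linear time algorithm for disjoint paths in planar digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Directed Disjoint Paths problem, the input is a digraph with terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, and the goal is to link each $s_i$ to $t_i$ by vertex-disjoint directed paths. On planar digraphs, Schrijver [SIAM J. Comput., '94] solved it in time $n^{O(k)}$, and Cygan, Marx, Pilipczuk and Pilipczuk [FOCS 2013] in time $2^{2^{O(k^2)}}\cdot n^{O(1)}$. The polynomials involved have large degree even for small $k$, and recent algorithms for detours in planar digraphs were designed to avoid them.

We give a deterministic algorithm with running time $2^{O(k^2)}\cdot n^{1+o(1)}$. Up to the factor $n^{o(1)}$, this matches the best bound known for undirected planar graphs. The idea is to build a tree reaching all faces along which some solution reads only short words. Finding the paths then becomes an instance of 2-SAT of linear size.

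## 1 Introduction

Directed Disjoint Paths is the basic subroutine for detours in planar digraphs. Fomin et al. [9] reduced Directed Long Detour to its case $k=3$, and Jacob, Włodarczyk and Zehavi [12] to its case $k=2$. These cases are NP-hard in general digraphs [10], but polynomial-time solvable in planar ones by Schrijver's algorithm [17]. Hatzel, Majewski, Pilipczuk and Sokołowski [11] pointed out that the degree of this polynomial has at least two digits for $k=3$. They bypassed it with a linear-time algorithm for two paths when three of the terminals lie on one face. The question that motivated them, whether a non-shortest path can be found in polynomial time in every digraph, has since been answered by Chen, Wein and Zhang [5]. The cost of the subroutine has remained an obstacle.

For undirected planar graphs the picture is much better. Linear time for fixed $k$ goes back to Reed et al. [15]. Lokshtanov et al. [13] obtained $2^{O(k^2)}n^{O(1)}$ and asked for linear dependence on $n$, which Cho, Oh and Oh [6] achieved. All three algorithms reduce the graph by deleting irrelevant vertices, and the last two exploit the small treewidth of what remains. In digraphs the known irrelevant vertex rule leaves large grids untouched. The best published bound is $2^{2^{O(k^2)}}n^{O(1)}$, by Cygan et al. [7]. We know of no almost-linear algorithm even for $k=2$, although there is one when both paths must be shortest [14].

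We prove the following two results.

**Theorem 1.1.** *Directed Disjoint Paths in planar digraphs can be solved deterministically in time $2^{O(k^2)}\cdot n^{1+o(1)}$. The algorithm returns the paths if they exist.*

**Theorem 1.2.** *There is $d=O(k2^k)$ with the following property. Suppose that a plane digraph has $d$ disjoint concentric directed cycles of alternating orientation, and that all terminals lie strictly outside the outermost one. If a solution exists, then some solution avoids the innermost cycle and its interior.*

Theorem 1.2 improves the bound $2^{O(k^2)}$ of [7]. An exponential bound is necessary [2].

For Theorem 1.1 we follow Schrijver and describe a solution by the words that curves read as they cross it. We look for a tree reaching all faces along which these words have length $2^{O(k)}$. A breadth-first tree that minimizes changes of crossing direction fails in two kinds of places: *rings* of many alternating cycles, and long *spirals* of the solution. In both we compute a reference linkage and let the tree follow it. The spirals depend on the unknown solution, and we locate them by comparing $2^k$ minimum-cost flows.

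Several ingredients come from earlier work. Tree-valued constraints and their reduction to 2-SAT are from [17]. Alternation, rings, bundles and the control of winding by a reference linkage are from [7]. A tree that follows such a linkage, and the count of $2^{O(k^2)}$ homotopy classes, appear for undirected graphs in [13]. Lemma 3.2 uses the parity argument of [1] and the reflection trick of Schaefer and Štefankovič [16]. Lemma 2.1 extends the leftmost-path argument used in [11].

The proof uses planarity throughout. It does not cover the digraphs of bounded genus or with an excluded minor that are mentioned in [11].

## 2 Preliminaries

**Graphs and curves.** Digraphs are simple, weakly connected and embedded in the sphere, so they have $O(n)$ arcs. Opposite arcs are allowed. A *linkage* is a family of vertex-disjoint directed paths, and a *solution* is a linkage joining each $s_i$ to $t_i$.

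Curves are in general position. A curve through a vertex is perturbed to pass beside it. We write $|\gamma\cap L|$ for the number of crossings of a curve $\gamma$ with a linkage $L$. When we work inside a region, arcs are subdivided where they cross its boundary. Homotopies fix the ends of curves. A simple curve is *monotone* if all arcs that cross it do so in the same direction.

We use one fact repeatedly. Let $S$ be a set of faces of a digraph drawn in a disc or a strip. If every arc between $S$ and its complement has $S$ on its left, then these arcs form a flow whose sources and sinks lie on the boundary.

A number is *bounded* if it is at most $2^{O(k)}$. We write $a\approx b$ if $|a-b|$ is bounded, and $a\lesssim b$ if $a-b$ is bounded from above. Each bound depends only on those introduced before it, and the algorithm can compute it.

**Annuli.** A *traversal* of an annulus $A$ is a directed path in $A$ from one boundary curve to the other. A *crossing system* is a family of disjoint traversals. Its *pattern* is the cyclic sequence of their directions.

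Let $P$ be a crossing system with $m\ge1$ traversals. In the universal cover of $A$, a strip, number their lifts $P_j$ ($j\in\mathbb Z$) from left to right. The *height* $H_P$ equals $j$ between $P_j$ and $P_{j+1}$. A curve in $A$ with distinct ends, whose lift changes height by $t$, is homotopic in $A$ to a simple curve that crosses $P$ exactly $|t|$ times.

If a subannulus separates the boundary curves of $A$, then $P$ contains a crossing system of it with the same pattern. To get one, take the leftmost subpath of each lift that traverses the subannulus.

**Lemma 2.1.** *Let $P$ and $R$ be crossing systems of $A$ with the same pattern, of length $m$. Then $P\cup R$ contains a crossing system $P'$ with the same pairs of ends as $P$, such that every curve $\gamma$ in $A$ with distinct ends is homotopic in $A$ to a simple curve crossing $P'$ at most $|\gamma\cap R|+8m$ times.*

*Proof.* Number the lifts so that $P_j$ and $R_j$ have the same direction. The function $D=H_P-H_R$ is invariant under deck transformations. Both heights are monotone along each boundary line, so there $D$ takes values in an interval of length $m$.

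Cover these two intervals by at most four intervals of the form $[im,(i+1)m]$. Let $g$ be the continuous function with $g(0)=0$ that has slope $1$ on them and slope $0$ elsewhere. Put
$$H=H_R+g(D)=\max_i\ \min\big(H_R+g(im),\ H_P-im+g(im)\big).$$

Each $g(im)$ is a multiple of $m$. So the set $\{H\ge j\}$ is built by unions and intersections from regions to the right of lifts $P_{j'}$ and $R_{j'}$ with $j'\equiv j \pmod m$. These lifts all have the same direction, so the boundary of the set is a flow.

On each boundary line, $H-H_P$ is a constant multiple of $m$. Hence this flow has one source and one sink, and they project to the two ends of one traversal of $P$. Choose a path $P'_j$ in the flow, periodically in $j$.

On faces that share a point, $H$ differs by at most one, because $H_P$ and $H_R$ do. So the paths $P'_j$ are disjoint and project to a crossing system $P'$. Since $|H-H_R|\le4m$, the path $P'_j$ lies between $R_{j-4m}$ and $R_{j+4m}$. Therefore $|H_{P'}-H_R|\le 4m$, and the lemma follows. ∎

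**Words.** Let $\mathbb F$ be the free group on $g_1,\dots,g_k$, and let $L$ be a linkage of $k$ paths. A curve *reads* $g_i$ when it crosses the $i$-th path from left to right, and $g_i^{-1}$ when it crosses from right to left.

Let $Z$ be a finite set of points containing the ends of $L$. A *bigon* is a disc free of $Z$ that is bounded by a subpath of $L$ and a piece of a curve. Consider simple curves that are disjoint except at their ends, each closed or joining two points of $Z\setminus L$. An isotopy of $L$ fixing $Z$ removes all their bigons. After that, each curve has the fewest crossings possible in its homotopy class in the complement of $Z$ [8, Section 1.2]. The isotopy does not change the reduced words of the non-closed curves.

**Lemma 2.2.** *Suppose that $|Z|=O(k)$, and that $O(k)$ curves as above have no bigons and a bounded number of crossings with $L$. Then the tuple of words they read belongs to a list that depends only on $k$ and the bounds. The list has size $2^{O(k^2)}$ and can be computed in that time.*

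*Proof.* Extend $L$ to a tree with vertex set $Z$ by adding $O(k)$ edges one at a time. The curves cut the complement of the current forest into regions, and a new edge need not visit any region twice. So each new edge at most doubles the number of crossings, up to an additive $O(k)$, and this number stays bounded.

Remove the bigons with the new edges, and cut the sphere along the tree. We get a polygon with $O(k)$ sides, in which the curves are disjoint chords, none with both ends inside the same side. The chords fall into $O(k)$ parallel classes. There are $k^{O(k)}$ choices for the labelled plane tree, the classes and the names of the curves. There are $2^{O(k)}$ choices for the size of each class. These data determine the words. ∎

**Flows.** We use the following theorem of van den Brand et al. [4]. A minimum-cost flow in a digraph with $M$ arcs and polynomially bounded integer data can be computed deterministically in time $M^{1+o(1)}$. The same bound holds for shortest paths with negative lengths, and so for optimal dual potentials. Thus we can minimize a linear function subject to $M$ difference constraints, with such data, in time $M^{1+o(1)}$.

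## 3 Irrelevant vertices

In this section we prove Theorem 1.2, in a stronger form that we need later.

Fix disjoint concentric directed cycles $C_1,\dots,C_N$ of alternating orientation. Their *ring* is an annulus slightly larger than the region between $C_1$ and $C_N$. Let $L$ be a linkage. Let $Z$ be a finite set that contains the ends of $L$, avoids the ring, and has a point on each side of it.

We call $L$ *rigid* if it is the only linkage with its pairs of ends in $L\cup C_1\cup\dots\cup C_N$. Suppose that $L$ has the fewest arcs outside some family of disjoint cycles that includes ours. Then $L$ is rigid. Indeed, a competitor would use the same arcs outside the cycles, so the two would differ by a circulation on the cycles. This circulation is zero because neither linkage contains a whole cycle.

We call $L$ *$\lambda$-repetitive* if, along any curve in the ring, every $\lambda$ consecutive crossings contain a nonempty run in which each path occurs an even number of times. By the pigeonhole principle applied to parities of prefixes, a linkage of $k$ paths is $2^k$-repetitive. A crossing system with $m$ traversals of an annulus containing the ring is $2m$-repetitive, since the parities are determined by the height modulo $2m$.

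For the rest of the section, assume that $L$ is rigid and $\lambda$-repetitive.

**Lemma 3.1.** *Let $D$ be a closed disc bounded by a subpath $P$ of $L$ and a curve $\delta$, with interior disjoint from $L$ and $Z$. Let $x\in D$, and let $C_j$ be separated from $x$ by two other cycles. Then some curve in $D$ joins $x$ to $\delta$ and avoids $C_j$.*

*Proof.* Suppose not. Let $C$ be either of the two cycles next to $C_j$ on the side of $x$. The closure of the component of $D\setminus C$ containing $x$ avoids $\delta$. The cycle $C$ is not contained in $D$, since both its sides meet $Z$. So a subpath of $C$ that bounds this component crosses $D$, has both ends on $P$, and separates $x$ from $\delta$.

The two cycles have opposite orientations. Hence $x$ is on the left of one of these subpaths and on the right of the other. So one of them leads from an earlier vertex of $P$ to a later one. Using it in place of the corresponding part of $P$ contradicts rigidity. ∎

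A *band* is a disc $\Delta$ with two disjoint boundary segments, its *bottom* and *top*, such that $L\cap\Delta$ consists of disjoint *strands* joining them.

**Lemma 3.2.** *There is no band with $\lambda$ strands such that its bottom lies in the ring, on one side of $\lambda$ consecutive cycles, and every curve in the band from bottom to top crosses all these cycles.*

*Proof.* Suppose there is one. Shrink it to a nonempty run of strands in which each path occurs an even number of times. Call the ends of the strands *ports*.

Let $\psi$ be a homeomorphism from the complementary disc onto $\Delta$ that exchanges the two ports of each strand. For each path, list its strands $e_1,\dots,e_{2r}$ in the order of traversal. Let $O_i$ be its subpath between $e_{2i-1}$ and $e_{2i}$. The curves $\psi(O_i)$, over all paths, are disjoint, and $\psi(O_i)$ joins the first port of $e_{2i-1}$ to the last port of $e_{2i}$.

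It suffices to link these pairs of ports inside $\Delta$ using the strands and the cycles. This gives a linkage without the subpaths $O_i$, contrary to rigidity. There are at most $\lambda/2$ pairs, they do not cross, and each strand has exactly one port in use.

First consider a grid with the strands as directed vertical lines and with $\lambda$ alternating horizontal lines. We spend one horizontal line on each pair; one of any two consecutive lines has the right direction. Link the pairs with both ports at the bottom on the lowest lines, innermost first. Treat the top symmetrically. The remaining pairs keep their left-to-right order. Move those that must go right, starting with the rightmost. Then move those that must go left, starting with the leftmost.

Now transfer this routing to $\Delta$. For each of the $\lambda$ cycles, take the component of its complement in $\Delta$ that contains the bottom. These sets are nested and avoid the top. Map each face formed by the strands and cycles to a grid cell. Its column is the number of strands to its left, and its row is the number of these sets that do not contain it.

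Crossing an arc from left to right corresponds to crossing at most two grid edges from left to right. Faces that share a point are mapped to cells around one grid vertex. Hence the preimages of the left sides of the grid paths have boundaries that are pairwise disjoint flows. Each flow meets the boundary of $\Delta$ only in its two ports, so it contains the required path. ∎

A component of $L$ in the ring is a *passage* if it is a traversal, and a *finger* otherwise. Each finger cuts off a disc from the ring.

**Lemma 3.3.** *There is $h=O(\lambda|Z|)$ such that every finger meets at most $h$ cycles. If $N>2h+\lambda+2$, then there are fewer than $\lambda$ passages. Moreover, let $A$ be the ring minus small neighbourhoods of the discs cut off by fingers. Then a core curve of $A$ that crosses each passage once forms no bigon with $L$.*

*Proof.* Let $F$ be a finger with ends on the boundary curve $d$ next to $C_1$. A point is *beyond* $C_j$ if $C_j$ separates it from $d$. The *children* of $F$ are the maximal fingers in its disc. Its *cell* is this disc minus the discs of the children.

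Suppose that $x\in F$ is beyond $C_j$. Apply Lemma 3.1 to the cell of $F$. We get a curve in the cell, beyond $C_{j-2}$, from $x$ to a point of a child. We can repeat the step from that point. So if $F$ has a point beyond $C_{\lambda+2M+3}$, there is a simple curve $\sigma$ beyond $C_{\lambda+3}$ that crosses $M$ nested fingers once each and crosses nothing else.

No piece of $\sigma$ between consecutive crossings bounds, together with a subpath of $L$, a disc whose interior avoids $L$ and $Z$. Such a disc would contain one of the two halves into which the piece cuts a cell. It would then contain a point of $d$, contrary to Lemma 3.1.

Cut the sphere along $\sigma$. The subpaths of $L$ with both ends on $\sigma$ divide the resulting disc into regions, which form a tree. By the previous paragraph, every leaf contains a point of $Z$ or an end of $\sigma$. So all but $O(|Z|)$ gaps between consecutive crossings belong to regions of degree two that contain neither.

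If $M$ is a large enough multiple of $\lambda|Z|$, then $\lambda-1$ consecutive gaps on one side of $\sigma$ belong to such regions. Together these regions give a band with $\lambda$ strands and bottom along $\sigma$. Each strand reaches $d$ before it returns to $\sigma$, and $d$ avoids $\sigma$. So a piece of $d$ separates the bottom of the band from its top. This contradicts Lemma 3.2, and proves the bound on fingers.

The boundary curves of $A$ are now separated by more than $\lambda+2$ cycles. Any $\lambda$ consecutive passages would form a band forbidden by Lemma 3.2.

Finally, consider an innermost bigon with the core curve. Extend it across the other half of $A$, between its two passages. This gives a disc as in Lemma 3.1, with $\delta$ on one boundary curve of $A$ and with points on the other. That is again a contradiction. ∎

*Proof of Theorem 1.2.* Take a rigid solution. Let $Z$ consist of the terminals and one point inside the innermost cycle, and apply Lemma 3.3 with $\lambda=2^k$.

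If there are passages, the solution joins them in pairs inside the core curve. At least two of the resulting regions are bounded by a single subpath. One of them avoids $Z$, so it is a bigon. Hence there are no passages, and the solution does not reach the innermost cycle. ∎

## 4 Directed Disjoint Paths

In this section we prove Theorem 1.1. By attaching new terminals, we may assume that each terminal has degree one. We describe the algorithm on an instance that has a solution. On other instances, or after a wrong guess, we abort any step that fails or exceeds its time bound. The output is always checked.

Let $\Pi$ be the plane graph with one node in each face and one at each non-terminal vertex. It has the edges of the dual graph, and a *radial* edge from each non-terminal vertex to the face in each of its corners. We identify faces with their nodes and choose one face as the *root*. Let $Z$ consist of the root, the terminals and the faces containing them.

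**Layers.** Let $U_0$ consist of the root. To get $U_j$ from $U_{j-1}$, first add all faces that share a vertex with a face of $U_{j-1}$. Then add all faces reachable by crossing arcs from left to right if $j$ is odd, and from right to left if $j$ is even.

Recording how each node is first reached gives a spanning tree $T_0$ of $\Pi$. For each $j$, a root path of $T_0$ has at most one visit to a vertex and one monotone curve.

The set $U_j$ is connected in the dual graph. So each component of the dual graph minus $U_j$, called a *region*, is bounded by a cycle. This cycle is directed, and its orientation depends on the parity of $j$. Cycles for different $j$ are disjoint. The regions form a tree under inclusion, and the root path of a face enters the regions containing that face in order.

Whenever a region and its $d-1$ nearest ancestors contain no terminal, delete everything strictly inside its cycle. It suffices to treat the outermost such regions. Deleting inside one of them does not affect the cycles used for another, so Theorem 1.2 shows that a solution survives. Recompute the layers. Chains of terminal-free regions now have bounded length.

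Fix a bounded $h\geq 2^{k+2}$ that is valid in Lemma 3.3 whenever $\lambda,|Z|\le 2^{k+2}$. The regions that contain terminals form fewer than $4k$ maximal chains, each with a constant set of terminals. For each chain with more than $10h$ regions, drop its outermost cycle and take the ring of the others. These rings are pairwise disjoint and avoid $Z$.

The *middle* of a ring consists of the faces separated from each of its boundary curves by at least $3h$ cycles. We obtain the following property.

$(\ast)$ A subpath of a root path of $T_0$ with no face in the middle of a ring consists of boundedly many monotone curves and visits to vertices.

**Ring tubes.** A *tube* is a tree in the dual graph. It is *good* for a solution $Q$ if it lies in an annulus $A$ such that:

- $A$ avoids $Z$, and $Q\cap A$ is a crossing system, possibly empty;
- every path of the tube is homotopic in $A$ to a simple curve with boundedly many crossings with $Q$.

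**Claim 1.** *In time $2^{O(k^2)}n^{1+o(1)}$ we can list $2^{O(k^2)}$ families of tubes. Each family has one tube in each ring, containing its middle. For one family there is a solution for which all these tubes are good, with pairwise disjoint annuli and with at most $12\cdot2^k$ crossings in the definition.*

*Proof.* Let $Q$ be a solution with the fewest arcs outside the cycles of the rings. By Lemma 3.3, each ring contains an annulus $A$ in which $Q$ is a crossing system with $m<2^k$ traversals. This annulus contains everything between the $(h+1)$-st cycles from the two ends. Apply Lemma 2.2 to the core curves of these annuli. It lets us guess all their patterns at once.

For each ring we compute a crossing system $R$ with the guessed pattern and the fewest arcs outside the cycles. If $m=0$, it is empty. Otherwise, consider integer functions $H$ on the faces and vertices in the universal cover of the ring, subject to three conditions:

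- the deck transformation increases $H$ by $m$;
- $H(v)\le H(F)\le H(v)+1$ whenever a vertex $v$ lies on a face $F$;
- each arc between $\{H<j\}$ and $\{H\ge j\}$ is oriented, relative to these two sets, as the pattern prescribes for the $j$-th traversal.

The cost of $H$ is the number of arcs of the ring, outside the cycles, across which $H$ changes. A crossing system with our pattern gives such a function of equal cost. Conversely, the boundary of the far-left component of $\{H<j\}$ contains a traversal. These traversals form a crossing system with our pattern and no larger cost.

Describe each value of $H$ by the $m$ integers $\lfloor (H-r)/m\rfloor$ for $0\le r<m$. Then all conditions become difference constraints and the cost becomes linear. So $R$ can be found in time $(mn)^{1+o(1)}$.

The system $R$ is rigid and $2m$-repetitive. Apply Lemma 3.3 to $R$ and the subring that omits $h+2$ cycles at each end. Any two faces of the middle are joined in this subring by a curve that crosses $R$ fewer than $2m$ times. Let the tube be a shortest-path tree from one face of the middle to all the others. Here we use only faces meeting the subring, and length is the number of crossings with $R$. The tube lies in $A$, and each of its paths crosses $R$ at most $4m$ times.

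Finally, $R$ contains a crossing system of $A$ with the same pattern as $Q\cap A$. Rerouting $Q$ in each $A$ by Lemma 2.1 makes all tubes good. ∎

Fix the right family of *ring tubes*. Call a solution *tame* if it is as in Claim 1.

For each terminal, take the root path in $T_0$ of its face. Remove the part between its first and last visit to each ring tube. Let $\Gamma$ be the union of the remaining parts, the ring tubes, and segments joining the terminals to their face nodes. It is connected and contains $Z$.

By $(\ast)$, the remaining parts consist of boundedly many visits to vertices and boundedly many internally disjoint monotone curves. We call these curves *bundles*. Let $X$ consist of $Z$, the ends of the bundles, and one point of each ring tube.

From now on, $Q$ is a tame solution with the fewest crossings with bundles.

For each nonempty $J\subseteq\{1,\dots,k\}$, we compute a linkage $R_J$ from $\{s_i:i\in J\}$ to $\{t_i:i\in J\}$ with the fewest crossings with bundles. The pairing is not prescribed, so this is a minimum-cost flow problem.

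**Spirals.** Let $b$ be a monotone curve whose interior avoids the ring tubes, and let $L$ be $Q$ or some $R_J$. A *turn* is a subpath of $L$ between two consecutive crossings with $b$. Cut the sphere along $b$. In the resulting disc, the turns are disjoint chords from one side of $b$ to the other. So they are linearly ordered, and each path visits its crossings in their order along $b$ or in the reverse order.

A turn, closed up along $b$, gives a closed curve that separates the two ends of its path.

A *strip* is the closed region between two consecutive turns. It is *clean* if it contains no point of $X$ and, when $L=Q$, meets no ring tube. A clean strip meets $L$ only in its two turns, since any other part of $L$ in it would bring a terminal. A *block* is a maximal run of clean strips.

**Claim 2.** *Only boundedly many strips are not clean. Each of them is within a bounded number of strips of one that contains a point of $X$, or of the first or last turn.*

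*Proof.* Boundedly many strips contain points of $X$. Suppose that a ring tube meets a strip in a run of strips free of $X$. The tube contains a point of $X$ and avoids the interior of $b$. So one of its paths leads from this strip, within the run, to the first or last turn of the run.

Its algebraic intersection number with $Q$ is the number of strips it passes, up to one. This number is bounded because the tube is good. ∎

Number the crossings of $L$ along $b$. In a block, each turn leads from crossing $j$ to crossing $j+p$ for a fixed $p\ne0$, the *shift*. We have $|p|\le k$, since at most $k$ crossings start no turn and at most $k$ end no turn.

Follow a turn closely inside a clean strip, and close up along $b$. We get a closed curve that crosses $b$ once and crosses $L$ exactly $|p|$ times. These crossings have the same direction, so they lie on distinct paths. Two such curves, more than $k$ strips apart, bound an *annulus of the block*. In it, $L$ is a crossing system of $|p|$ equally directed traversals, and $b$ is a single segment.

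**Claim 3.** *Let $b$ be a bundle, let $A$ be an annulus of a block of $L$ with shift $p$, and let $\sigma=b\cap A$. Suppose that $|p|$ disjoint paths traverse $A$ in the same direction as $L$ and cross $\sigma$ at most $t$ times in total. Then $|L\cap\sigma|\le t+8k$.*

*Proof.* Reroute $L$ in $A$ by Lemma 2.1. On a monotone curve, the number of crossings is the absolute value of the algebraic intersection number. So the new linkage crosses $\sigma$ at most $t+8k$ times. Suppose that this is fewer than before.

The old traversals minus the new ones form a cycle in $A$. It is homologous to a positive multiple of a boundary curve $c$ of $A$, oriented along its turn. The ends of all bundles lie outside $A$, and $c$ crosses each bundle only in the direction in which arcs do. So no bundle gains crossings, and $b$ loses some.

For $L=R_J$ this contradicts minimality. For $L=Q$, the new solution is the image of $Q$ under a homeomorphism supported in $A$. This homeomorphism fixes $Z$ and the ring tubes, so the new solution is tame. Again we have a contradiction. ∎

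For a segment $\sigma$ of a bundle, let $\tau(\sigma)$ be the sum of $1/|p|$ over the turns of $Q$ that start in $\sigma$ and lie in a block, where $p$ is the shift of that block. Thus $\tau$ is additive and counts revolutions. Every path of $Q$ crosses $\sigma$ at most $\tau(\sigma)$ times, up to a bounded error.

The algorithm does not know $\tau$, but it can find paths that keep pace with it.

**Claim 4.** *In time $2^{O(k)}n$ we can partition each bundle into boundedly many segments, and assign to each segment $\sigma$ a path $P$ of some $R_J$, so that $|P\cap\sigma'|\approx\tau(\sigma')$ for every subsegment $\sigma'\subseteq\sigma$.*

*Proof.* We first show that every path $P$ of every $R_J$ satisfies $|P\cap\sigma|\lesssim\tau(\sigma)$ on every segment $\sigma$. By Claim 2, we may assume that $\sigma$ is the segment of an annulus of a block of $R_J$. Let $p$ be its shift.

The net flow of $R_J$ across this annulus is $|p|$, and it is determined by the positions of the terminals. So $|p|$ paths of $Q$ traverse the annulus in the same direction. Claim 3 gives $|R_J\cap\sigma|\lesssim|p|\,\tau(\sigma)$. The $|p|$ paths of the block share these crossings evenly, which proves the bound.

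Conversely, let $\sigma$ be the segment of an annulus of a block of $Q$. Let $I$ be the set of paths that traverse this annulus. It separates their sources from their sinks, so all paths of $R_I$ traverse it too. By Claim 3, some path $P$ of $R_I$ satisfies $\tau(\sigma)\lesssim|P\cap\sigma|$.

Let $\beta$ be the bound on the number of blocks given by Claim 2. By dynamic programming along the bundle $b$, choose a partition into at most $2\beta+1$ segments, with a path for each, that maximizes $\sum|P\cap\sigma|$. By the second bound, the maximum is at least $\tau(b)$ minus a bounded number.

Now split one segment at the ends of $\sigma'$, and apply the first bound to all the other pieces. This gives $\tau(\sigma')\lesssim|P\cap\sigma'|$. ∎

**Claim 5.** *In time $2^{O(k)}n$ we can compute boundedly many* spiral tubes *with the following properties.*

(a) *Each is good for $Q$, and its annulus is an annulus of a block of $Q$ on a bundle.*

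(b) *For all but boundedly many turns of $Q$ on bundles, all faces along the turn belong to spiral tubes.*

*Proof.* Fix a segment $\sigma$ of a bundle $b$, with its path $P$ from Claim 4. Consider also the turns and strips of the single path $P$, and number all turns and strips along $b$.

Take a block of $Q$ with shift $p$, and the part of $\sigma$ that it covers. By Claim 4, the $i$-th turn of $P$ in this part starts and ends near the turn of $Q$ numbered $j(i)\approx|p|\,i+j_0$, for a constant $j_0$.

*The turns of $P$ are confined.* We show that, for a large enough bounded $B$, the $i$-th turn stays in the strips of $Q$ numbered $j(i)\pm B$. This holds provided it starts at least $2B$ crossings of $Q$ away from the ends of the part.

Suppose that it reaches the turn $j(i)+B$ of $Q$; the other side is symmetric. The next $k$ turns of $P$ along $b$ have both ends before the turn $j(i)+B/2$. In the cut disc, each of them separates the $i$-th turn of $P$ from the ends of the turn $j(i)+B$. So each of them meets that turn as well.

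Hence each of them crosses the strips between $j(i)+B/2$ and $j(i)+B$ in both directions, without crossing $b$. This contradicts Claim 3 with $t=0$.

*The shift of $P$ has the sign of $p$,* if the part is long. By Claim 2, some confined turn of $P$ lies in a block of the linkage $R_J$ that contains $P$. The closed curve next to this turn is a core curve of an annulus of the block of $Q$. The net flow of $R_J$ across it is nonzero and has the direction of $P$. It equals the net flow of the paths of $Q$ indexed by $J$, all of whose crossings have the direction of $Q$.

*The tubes.* Let $B'$ be a large enough bounded number. Call a strip of $P$ *deep* if it and the $B'$ strips on each side of it start in $\sigma$ and contain no point of $X$. For each maximal run of deep strips, take a dual tree that spans the faces in the run, stays in the run, and does not cross $P$. Such a tree exists because consecutive strips are joined across $b$.

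For (a), suppose that a strip of $Q$ that is not clean starts near a deep strip. By Claim 2, a nearby strip of $Q$ contains a point of $X$. Also by Claim 2, within a bounded distance on each side there is a run of clean strips of $Q$ long enough to confine a turn of $P$. The point of $X$ lies between these two turns of $P$. For large $B'$, this contradicts depth.

So a run of deep strips lies in an annulus of one block of $Q$. Each point in the strip $i$ of $P$ lies in a strip of $Q$ whose number is $\approx|p|\,i+j_0$.

Now follow a path of the tube. It does not cross $P$. Whenever it crosses $b$, its strip number changes by one for $P$ and by $|p|$ for $Q$, in the same direction. All other changes of the strip number for $Q$ are crossings with $Q$. Hence its algebraic intersection number with $Q$ is bounded. This number is its change of height in the annulus, so the tube is good.

For (b), take a turn of $Q$ that is far from all strips that are not clean and from the ends of its segment $\sigma$. All nearby turns of $P$ are confined to clean strips of $Q$. So the strips of $P$ between them are deep, and they contain our turn and the faces along it. ∎

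**Claim 6.** *Let $\mu$ be a monotone subpath of $T_0$ with no face in a ring tube or a spiral tube. Then $|\mu\cap Q|$ is bounded.*

*Proof.* Split $\mu$ into boundedly many parts, each either contained in a bundle or internally disjoint from $\Gamma$. In the first case apply Claim 5(b). So assume the second case, and consider the turns of $Q$ on $\mu$.

Each turn, closed up along $\mu$, separates two terminals. So the turn meets $\Gamma$. Boundedly many turns meet the vertices visited by $\Gamma$. By Claim 2, boundedly many meet ring tubes. Every other turn crosses some bundle $b$. It does so only once, because a closed curve cannot cross $b$ twice in one direction without crossing back.

Therefore such a turn ends within the turn on $b$ that starts at this crossing, unless the crossing is the last one of its path on $b$. If there were too many turns on $\mu$, Claim 5(b) would put a face of $\mu$ in a spiral tube. ∎

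**The spanning tree.** We grow a spanning tree $T$ of $\Pi$ from the root. Normally we add a new node by the edge to its parent in $T_0$. As soon as the tree first contains a face of some tube, we add all remaining faces of that tube, using edges of the tube.

Every root path of $T$ then consists of boundedly many paths of tubes and boundedly many subpaths of root paths of $T_0$. The latter have no inner face in a tube, so they cross $Q$ a bounded number of times, by $(\ast)$ and Claim 6. The former are handled by goodness. So every root path of $T$ is homotopic, in the complement of $Z$, to a curve with boundedly many crossings with $Q$.

Let $\mathbb T$ be the Cayley tree of $\mathbb F$, with the midpoints of its edges added. For a node $x$, let $f_Q(x)\in\mathbb T$ be the reduced word read along its root path in $T$. If $x$ is a vertex of $Q$, the path ends halfway through a crossing, and $f_Q(x)$ is the corresponding midpoint. All these words have bounded length.

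For an edge $e=xy$ of $\Pi$, let $\varphi(e)$ be the reduced word read along the root path to $x$, then $e$, and then the root path back from $y$.

For a terminal $z$, let $u_z$ be the value of $f_Q$ at its face. The root paths of these faces can be drawn disjointly. By Lemma 2.2, we can guess the tuple $(u_z)$ among $2^{O(k^2)}$ candidates.

This tuple determines $\varphi$. The dual loop around $z\in\{s_i,t_i\}$ has the word $u_zg_i^{\pm1}u_z^{-1}$. The word of any other edge is the product of these words over the terminals enclosed by its fundamental cycle, in their order around $T$. We discard the guess unless the product over all terminals is trivial.

**Claim 7.** *Given $\varphi$, we can compute in time $2^{O(k^2)}n$ a subtree $\mathrm{Dom}(x)\subseteq\mathbb T$ of size $2^{O(k^2)}$ for each node $x$, such that $f_Q(x)\in\mathrm{Dom}(x)$.*

*Proof.* Let $W$ be the list from Lemma 2.2 for a single non-closed simple curve, with a large enough bound on the number of crossings. We reduce its words.

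Suppose that $x$ is in a ring tube, and let $y$ be the first face of that tube added to $T$. The root path of $y$ uses only other tubes, whose annuli avoid $y$. So its homotopies avoid $y$ as well, and $f_Q(y)\in W$. By goodness, $f_Q(x)\in W\cdot W$.

Suppose that $x$ is in a spiral tube. Join two faces of the tube by a dual edge of its bundle that crosses $P$. Together with the tube, this edge gives a loop based at $x$ that goes once around the annulus. Let $\omega$ be the product of $\varphi$ along this loop. These products can be computed for all $x$ by one search of the tube.

The word $f_Q(x)^{-1}\omega f_Q(x)$ is the reduced word read along the loop. It is nonempty and all its letters have the same sign, so it is cyclically reduced. Hence $f_Q(x)$ lies on the axis of $\omega$ in $\mathbb T$. Since its length is bounded, there are boundedly many candidates.

For any other node $x$, let $y$ be the last face of a tube on its root path, or the root if there is none. The path from $y$ to $x$ is simple and crosses $Q$ a bounded number of times. So $f_Q(x)$ is within distance $1/2$ of $f_Q(y)\cdot W$.

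In each case, let $\mathrm{Dom}(x)$ be the smallest subtree containing the candidates. ∎

We have reduced our task to $2^{O(k^2)}$ instances of the following problem.

> **Tree Labelling**
>
> **Input:** The graph $\Pi$, the words $u_z$ and $\varphi(e)$, and the subtrees $\mathrm{Dom}(x)$.
>
> **Question:** Can we choose $f(x)\in\mathrm{Dom}(x)$ for all nodes $x$ so that the following conditions hold?
>
> 1. Each face gets an element of $\mathbb F$, and the face of each terminal $z$ gets $u_z$.
> 2. If a dual edge $e=xy$ crosses its arc from left to right, then $f(x)^{-1}\varphi(e)f(y)\in\{1,g_1,\dots,g_k\}$.
> 3. If $e=xy$ is a radial edge, then $f(x)$ and $\varphi(e)f(y)$ are at distance at most $1/2$.

For the right guesses, $f_Q$ is such a labelling.

Conversely, every labelling gives a solution. Label each arc by the element in condition 2. Around a non-terminal vertex, condition 3 places the suitably translated values of all incident faces at the ends of one edge of the Cayley tree. So the incident arcs with a nontrivial label all carry the same $g_i$, and they alternate between entering and leaving. The arcs at $s_i$ and $t_i$ carry $g_i$ by condition 1.

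Hence the arcs labelled $g_i$ form a unit flow from $s_i$ to $t_i$, and these $k$ flows are vertex-disjoint. Taking a path in each gives a solution.

It remains to prove the following lemma.

**Lemma 4.1.** *Tree Labelling can be solved in time $2^{O(k^2)}\cdot n$.*

*Proof.* Deleting a half-edge of $\mathbb T$ leaves two *half-trees*. For each node $x$ and each half-edge in $\mathrm{Dom}(x)$, use a Boolean variable that says on which side $f(x)$ lies. An assignment describes a point of $\mathrm{Dom}(x)$ exactly when no two chosen half-trees are disjoint. This is a set of 2-clauses. So is condition 1, which ties together the two halves of each edge and fixes some values.

Conditions 2 and 3 say that the pair $(f(x),\varphi(e)f(y))$ avoids certain products of two half-trees. These are the pairs of half-trees that are too far apart and, for condition 2, the two sides of an edge taken in the wrong order. So these conditions are also conjunctions of 2-clauses. We obtain them by listing the clauses satisfied by all allowed pairs of values.

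The formula has size $2^{O(k^2)}n$, and 2-SAT can be solved in linear time [3]. ∎

There are $2^{O(k^2)}$ guesses for the patterns of the rings and for the words $u_z$. For each, the layers, flows, tubes, spanning tree and labelling are computed in time $2^{O(k^2)}n^{1+o(1)}$. This proves Theorem 1.1.
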